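\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newenvironment{myremark}{\par\smallskip\noindent$\triangleleft$ Remark:}{$\triangleright$\par\smallskip}

\newcommand{\dd}{\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\del}{\partial}
\newcommand{\delbar}{\overline{\partial}}
\newcommand{\re}{\mathrm{Re}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}

\title{The Brunn-Minkowski Inequality for Analytic Capacity and Its Cases of Equality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
Analytic capacity $\gamma$ is known to be superadditive under Minkowski addition in two classical situations, namely for two continua and for two compact subsets of a line. We prove that $\gamma(E+F)\ge\gamma(E)+\gamma(F)$ for all nonempty compact plane sets. For sets of positive capacity, we show that equality holds exactly when the sets become convex and positively homothetic once their holes are filled. The proof replaces bounded holomorphic functions with real potentials having no critical points. We construct nearly extremal potentials of this kind from a singularly-perturbed Dirac system, and we combine two of them by a mountain-pass convolution. The convolution is superharmonic away from the sum of the sets, and a topological argument in $\C^2$ shows that its sublevel sets are connected. These two properties yield the inequality. When equality holds, the mountain pass depends holomorphically on the point at which the convolution is evaluated, and a formula of Smith then forces the dependence to be affine.
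\end{abstract}
\maketitle

\section{Introduction}
By the analytic capacity of a compact set $E\subset\C$ we mean the number
\begin{equation}
\gamma(E):=\sup_f|f'(\infty)|,\qquad f'(\infty):=\lim_{z\to\infty}z\,(f(z)-f(\infty)).
\end{equation}
Here $f$ ranges over the \emph{admissible} functions: those that are holomorphic on the unbounded component $\Omega_E$ of $\C\setminus E$ and satisfy $|f|\le 1$ and $f(\infty)=0$. This quantity was introduced by Ahlfors \cite{Ahlfors47}, and it vanishes precisely when $E$ is removable for bounded holomorphic functions. It scales like a length, so for nonempty compact sets with Minkowski sum $E+F:=\{a+b:a\in E,\ b\in F\}$ the Brunn-Minkowski problem takes the following form: \emph{is it always true that}
\begin{equation}
\gamma(E+F)\ge\gamma(E)+\gamma(F)\,?
\label{eq:BM}
\end{equation}
Two theorems of Pommerenke give a positive answer in opposite extremes.
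\begin{itemize}
\item If $E$ and $F$ are connected, then analytic capacity coincides with logarithmic capacity on all three sets, and \eqref{eq:BM} was proved in \cite{Pommerenke59}.
\item If $E$ and $F$ lie on a line, then analytic capacity is one quarter of length \cite{Pommerenke60}, and \eqref{eq:BM} is the Brunn-Minkowski inequality on $\mathbb{R}$. Here the sets may be totally disconnected.
\end{itemize}
The first result depends on the Riemann mapping theorem and the second on the ordering of the line. For general sets neither is available. This paper settles the general case.

\subsection{Related inequalities}
Borell proved Brunn-Minkowski inequalities for the Newtonian and logarithmic capacities of convex sets \cite{Borell83,Borell84}, and the cases of equality were found by Caffarelli, Jerison, and Lieb \cite{CJL96} and by Colesanti and Cuoghi \cite{ColesantiC05}. Akman \cite{Akman26} recently extended these results to arbitrary compact sets, and Clark and Laugesen \cite{ClarkL26} have done the same for a range of Riesz capacities. The method is to combine two equilibrium potentials by adding their level sets, and then to apply the maximum principle. It relies on each potential taking a single value on the whole of its set. The potential naturally attached to $\gamma$ (see Section~\ref{sec:comparison}) takes a separate unknown value on each component. Nor does \eqref{eq:BM} follow by comparison with logarithmic capacity, which is positive on many sets for which $\gamma$ vanishes.

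The behavior of $\gamma$ under unions is better understood. Tolsa \cite{Tolsa03} proved that $\gamma$ is countably semiadditive. Subadditivity with constant one was recently obtained by Zhong \cite{Zhong26} when one of the sets is a continuum, and by Sarkar \cite{Sarkar26} in general. These results give upper bounds. For Minkowski sums, the lower bound $\gamma(E+F)\ge\max\{\gamma(E),\gamma(F)\}$ is immediate, so the whole content of \eqref{eq:BM} lies in its sharp constant. We know of no published proof of \eqref{eq:BM} for general disconnected sets.

\subsection{Ahlfors and Garabedian functions}
\label{sec:classical}
We write $\widehat{E}:=\C\setminus\Omega_E$ and call $E$ \emph{full} if $E=\widehat{E}$. The set $\widehat{E}$ is the polynomial hull of $E$, so two applications of the maximum principle give
\begin{equation}
E+F\subset\widehat{E}+\widehat{F}\subset\widehat{E+F}.
\label{eq:hulls}
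\end{equation}
Filling $E$ and $F$ therefore changes no term of \eqref{eq:BM}. A \emph{regular} set is a finite union of disjoint closed Jordan regions with analytic boundaries. Each nonempty full compact set $K$ is the intersection of a decreasing sequence of regular sets $L_n$ whose interiors contain $K$, in which case we write $L_n\downarrow K$. The closed disk with center $z$ and radius $s$ is denoted $D(z,s)$. We will use the following known facts.
\begin{itemize}
\item[(F1)] (See \cite{Garnett72,Tolsa03}.) The set function $\gamma$ is monotone, is continuous along decreasing sequences of compact sets, and satisfies $\gamma(aE+b)=|a|\gamma(E)$. A compact set covered by countably many compact sets of zero capacity has zero capacity. There is exactly one admissible function $f_E$ with $f_E'(\infty)=\gamma(E)$, the \emph{Ahlfors function}.
\item[(F2)] (Garabedian \cite{Garabedian49}.) If $L$ is regular, there is a holomorphic function $q_L$ on $\Omega_L$ with $q_L(z)=1+O(z^{-2})$ as $z\to\infty$, such that $q_L$ and $f_L$ continue holomorphically across $\del L$ and
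\begin{equation}
f_Lq_L\tau=\ii\overline{q_L}\quad\text{on $\del L$},
\label{eq:Garabedian}
\end{equation}
where $\tau$ is the counterclockwise unit tangent.
\item[(F3)] (Smith \cite{Smith74}.) If $L_n\downarrow K$, then $f_{L_n}\to f_K$ and $q_{L_n}\to q_K$ locally uniformly on $\Omega_K\cup\{\infty\}$, where $q_K$ depends only on $K$. For each $z\in\Omega_K$,
\begin{equation}
\gamma(K\cup D(z,s))=\gamma(K)+s|q_K(z)|^2(1-|f_K(z)|^2)+o(s),\quad s\downarrow 0.
\label{eq:Smith}
\end{equation}
\item[(F4)] (Fisher \cite{Fisher72}.) For a full compact set $K$, let
\begin{equation}
K^*:=\{p\in K:\text{$\gamma(K\cap D(p,s))>0$ for all $s>0$}\}
\end{equation}
be the compact set of its \emph{essential points}. If $p\in K^*\cap\del K$, then $\limsup|f_K(z)|=1$ as $z\to p$ in $\Omega_K$.
\end{itemize}
Facts (F2) and (F3) are given in this normalization in \cite[Section 2.2]{Zhong26}. Facts (F3) and (F4) are needed only for the cases of equality.

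\subsection{Results and outline of the paper}
\subsubsection{Aside: the connected case}
It helps to recall why \eqref{eq:BM} holds for two nondegenerate continua. In that case $f_E$ and $f_F$ are conformal maps onto the unit disk. The function $\phi:=f_E^{-1}+f_F^{-1}$ has a single simple pole, at the origin, with residue $\gamma(E)+\gamma(F)$, and its cluster values on the unit circle lie in $E+F$. Hence $\phi$ takes each value in $\Omega_{E+F}$ exactly once, and $\phi^{-1}$ is an admissible function that proves \eqref{eq:BM}. For a regular set with $n$ components, however, the Ahlfors function has degree $n$, and $\phi$ becomes multivalued. Our strategy is to work with real-valued functions, for which a minimax principle can make the choice between branches.

\subsubsection{Generalization to arbitrary compact sets}
The main results are the following.
\begin{theorem}
All nonempty compact sets $E,F\subset\C$ satisfy $\gamma(E+F)\ge\gamma(E)+\gamma(F)$.
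\label{theorem:BM}
\end{theorem}
\begin{theorem}
Suppose that $E,F\subset\C$ are compact with $\gamma(E)>0$ and $\gamma(F)>0$. Then $\gamma(E+F)=\gamma(E)+\gamma(F)$ if and only if $\widehat{E}$ is convex and $\widehat{F}=a\widehat{E}+b$ for some $a>0$ and $b\in\C$.
\label{theorem:equality}
\end{theorem}
Theorem~\ref{theorem:BM} extends by induction to any finite number of summands. For example, with \cite{Pommerenke60} it gives the following estimate, in which $|\cdot|$ denotes length.
\begin{corollary}
For nonempty compact sets $S_1,\dots,S_n\subset\mathbb{R}$ and any angles $\theta_1,\dots,\theta_n$,
\[
\gamma(\ee^{\ii\theta_1}S_1+\cdots+\ee^{\ii\theta_n}S_n)\ge\tfrac14(|S_1|+\cdots+|S_n|).
\]
In particular, $\gamma(S_1\times S_2)\ge\tfrac14(|S_1|+|S_2|)$.
\end{corollary}

To describe the method, we say that a continuous function $H:\C\to\mathbb{R}$ is a \emph{test function} for a compact set $K$ if it is superharmonic on $\C\setminus K$ and
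\begin{equation}
\min_{\overline{V}}H=\min_{\del V}H\quad\text{for every nonempty bounded open set $V\subset\C$.}
\label{eq:min-principle}
\end{equation}
Note that $V$ is allowed to meet $K$. A \emph{potential of weight $c>0$ on $E$} is a continuous function $h:\C\to\mathbb{R}$ of the form
\begin{equation}
h(z)=\re(z)+\int\ln|z-\zeta|\,\dd\mu(\zeta),\qquad\mu\ge 0,\quad\operatorname{supp}\mu\subset E,\quad\mu(E)=2c.
\label{eq:potential}
\end{equation}
A smooth potential on $E$ without critical points is clearly a test function for $E$. In Section~\ref{sec:test} we show that the logarithmic growth of any test function bounds $\gamma$ from below, and that smooth potentials without critical points come arbitrarily close to attaining the bound. It then remains to build a test function for a sum of two sets out of potentials on the summands.
\begin{theorem}
For $j=1,2$, let $h_j$ be a potential of weight $c_j$ on a full compact set $E_j$. Define their mountain-pass convolution by
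\begin{equation}
H(z):=\inf_\Gamma\max_{w\in\Gamma}\left[h_1(w)+h_2(z-w)\right],
\label{eq:H}
\end{equation}
where $\Gamma$ ranges over all paths in $\C$, possibly constant, from $E_1$ to $z-E_2$. Then $H$ is continuous on $\C$ and superharmonic on $\C\setminus(E_1+E_2)$, and
\begin{equation}
H(z)\ge\re(z)+2(c_1+c_2)\ln|z|-O(1),\quad z\to\infty.
\label{eq:H-growth}
\end{equation}
If $h_1$ and $h_2$ are smooth and have no critical points, then $H$ is a test function for $E_1+E_2$.
\label{theorem:convolution}
\end{theorem}
The plan of first convolving and then comparing is that of Borell \cite{Borell83}, although both steps take a different form here. Theorems~\ref{theorem:convolution} and \ref{theorem:BM} are proved in Section~\ref{sec:convolution}. In Section~\ref{sec:equality} we prove Theorem~\ref{theorem:equality} by following the location of the mountain pass as $z$ varies.

\section{Test Functions for Analytic Capacity}
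\label{sec:test}
\subsection{A comparison principle}
\label{sec:comparison}
Let $L$ be regular, and set $\sigma:=q_L(1+f_L)$. From \eqref{eq:Garabedian} and its complex conjugate we get $\overline{\sigma}=-\ii\sigma\tau$, and hence $\sigma^2\tau=\ii|\sigma|^2$, on $\del L$. The closed form $\re(\sigma^2\,\dd z)$ therefore vanishes along $\del L$ and has no periods in $\Omega_L$. Its primitive $h_L$ is harmonic on $\Omega_L$ and constant on each boundary curve. The derivative of $h_L$ along the normal $-\ii\tau$, which points into $\Omega_L$, equals $|\sigma|^2\ge 0$. We extend $h_L$ continuously to $\C$ by making it constant on each component of $L$.

With a suitable constant of integration, the following formulae hold for $K=L$:
\begin{equation}
\begin{split}
G_K:=2\del h_K=q_K^2(1+f_K)^2&=1+2\gamma(K)z^{-1}+O(z^{-2}),\\
h_K(z)&=\re(z)+2\gamma(K)\ln|z|+o(1),\quad z\to\infty.
\end{split}
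\label{eq:hK}
\end{equation}
Here and below, $\del$ and $\delbar$ applied to functions are the Wirtinger derivatives. If $K$ is any nonempty full compact set and $L_n\downarrow K$, then by (F3) the functions $h_{L_n}$ converge locally uniformly on $\Omega_K$ to a harmonic function $h_K$ that also satisfies \eqref{eq:hK}.

\begin{lemma}
Let $H$ be a test function for a regular set $L$, and let $D$ be a closed disk whose interior contains $L$. Then
\begin{equation}
\min_D\,(H-h_L)=\min_{\del D}\,(H-h_L).
\label{eq:comparison}
\end{equation}
Consequently, if a nonempty compact set $K$ has a test function satisfying $H(z)\ge\re(z)+2c\ln|z|-O(1)$ as $z\to\infty$, then $\gamma(K)\ge c$.
\label{lemma:comparison}
\end{lemma}
\begin{proof}
Let $g$ be the Green's function of $\Omega_L$ with pole at infinity, extended by zero to $L$, and let $\delta>0$. The function $H-h_L-\delta g$ is continuous, and it is superharmonic off $L$, so its minimum over $D$ is attained on $L\cup\del D$. Suppose it is attained at a point $p$ in a component $L'$ of $L$. The function $h_L+\delta g$ is constant on $L'$ and has a strictly positive outward normal derivative on $\del L'$. It therefore exceeds its value at $p$ everywhere on the boundary of a thin neighborhood $V\subset D$ of $L'$. By the choice of $p$, it follows that $H>H(p)$ on $\del V$, which contradicts \eqref{eq:min-principle}. So the minimum is attained on $\del D$, and letting $\delta\downarrow 0$ gives \eqref{eq:comparison}.

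For the second statement, take $L_n\downarrow\widehat{K}$. Then $H$ is a test function for each $L_n$. If $c>\gamma(L_n)$, then $H-h_{L_n}\to+\infty$ as $z\to\infty$ by \eqref{eq:hK}, and this violates \eqref{eq:comparison} for large disks. Thus $c\le\gamma(L_n)$ for all $n$, and $\gamma(L_n)\to\gamma(K)$.
\end{proof}

The same comparison identifies the limit of an extremal sequence.
\begin{lemma}
Suppose that $L_n\downarrow K$, that $H_n$ is a test function for $L_n$, and that $H_n\to H$ locally uniformly on $\C$. If $H(z)\ge\re(z)+2\gamma(K)\ln|z|-O(1)$ as $z\to\infty$, then $H-h_K$ is constant on $\Omega_K$.
\label{lemma:uniqueness}
\end{lemma}
\begin{proof}
The function $W:=H-h_K$ is superharmonic on $\Omega_K$. Fix a closed disk $D$ whose interior contains $L_1$, and put $m:=\min_{\del D}W$. Passing to the limit in \eqref{eq:comparison} gives $W\ge m$ on $D\cap\Omega_K$. Since $W$ is bounded below near infinity, the extended minimum principle gives $W\ge m$ outside $D$ as well. So $W$ attains its minimum at a point of the domain $\Omega_K$, and it must be constant.
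\end{proof}

\subsection{Nearly extremal potentials from a Dirac system}
Let $E$ be a nonempty full compact set. Let $A\ge 0$ be smooth and compactly supported, with $A=1$ near $E$. For $\epsilon>0$ consider the system
\begin{equation}
\epsilon\delbar\psi_1=A\psi_2,\qquad\epsilon\del\psi_2=A\psi_1,\qquad\lim_{z\to\infty}(\psi_1,\psi_2)=(1,0).
\label{eq:Dirac}
\end{equation}
The combinations $u_\pm:=\psi_1\pm\overline{\psi_2}$ decouple it:
\begin{equation}
\epsilon\delbar u_\pm=\pm A\overline{u_\pm},\qquad\lim_{z\to\infty}u_\pm=1.
\label{eq:Vekua}
\end{equation}

We solve \eqref{eq:Vekua} by the standard argument of Vekua \cite{Vekua62}. Let $\delbar^{-1}$ denote convolution with $1/(\pi z)$. The real-linear operator $\mathcal{K}u:=\pm\epsilon^{-1}\delbar^{-1}(A\overline{u})$ is compact on the space of continuous functions on the Riemann sphere. Suppose that $u-\mathcal{K}u$ equals a constant $a$. Then $u$ is smooth by elliptic regularity. Put $\beta:=\pm\epsilon^{-1}\delbar^{-1}(A\overline{u}/u)$, where the quotient is taken to be zero at zeros of $u$. The function $\beta$ is continuous and vanishes at infinity, and $\delbar(u\ee^{-\beta})=0$ in the sense of distributions. Liouville's theorem gives $u=a\ee^{\beta}$. The case $a=0$ shows that $1-\mathcal{K}$ is injective, and hence invertible. The case $a=1$ then provides smooth solutions $u_\pm$ of \eqref{eq:Vekua} that \emph{have no zeros}.

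If $\varphi$ is smooth on $\C$ and is bounded and holomorphic near infinity, then Stokes' theorem gives
\begin{equation}
\varphi'(\infty)=\frac{1}{\pi}\iint\delbar\varphi,
\label{eq:Stokes}
\end{equation}
where integrals are taken over $\C$ with respect to area. Taking $\varphi=u_\pm^2$, we find that $u_\pm'(\infty)=\pm(\pi\epsilon)^{-1}\iint A|u_\pm|^2$, so both numbers are real. Taking $\varphi=u_+u_-$, for which $\delbar\varphi$ is purely imaginary, we find that their sum is imaginary and hence zero. Since $|u_+|^2+|u_-|^2=2(|\psi_1|^2+|\psi_2|^2)$, it follows that
\begin{equation}
c^\epsilon:=\frac{1}{\pi\epsilon}\iint A|u_+|^2=\frac{1}{\pi\epsilon}\iint A\left(|\psi_1|^2+|\psi_2|^2\right)>0.
\label{eq:c-epsilon}
\end{equation}

To estimate $c^\epsilon$, fix a smooth function $\chi$ with $0\le\chi\le 1$ that vanishes near $E$ and equals $1$ outside a compact subset of $\{A=1\}$. Applying \eqref{eq:Stokes} to $\varphi=\chi f_E\psi_1^2$ and using \eqref{eq:c-epsilon} gives
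\begin{equation}
\gamma(E)=\frac{1}{\pi}\iint\left(\frac{2A}{\epsilon}\chi f_E\psi_1\psi_2+f_E\psi_1^2\,\delbar\chi\right)\le\left(1+\epsilon\|\delbar\chi\|_\infty\right)c^\epsilon.
\label{eq:c-lower}
\end{equation}
Finally, define $h$ by \eqref{eq:potential}, taking for $\mu$ the measure with density $2(\pi\epsilon)^{-1}A|u_+|^2$. Then $h$ is a smooth potential of weight $c^\epsilon$ on the support of $A$. The difference $2\del h-u_+^2$ is entire and vanishes at infinity, so $2\del h=u_+^2\neq 0$ everywhere. Choosing $\epsilon$ small in \eqref{eq:c-lower}, we obtain the potentials that we need.
\begin{lemma}
Let $E$ be a nonempty full compact set, let $L$ be a compact set whose interior contains $E$, and let $\delta>0$. Then there is a smooth potential on $L$ that has no critical points and has weight at least $\gamma(E)-\delta$.
\label{lemma:Dirac}
\end{lemma}
\begin{myremark}
Up to normalization, \eqref{eq:Dirac} is the spectral problem of the defocusing Davey-Stewartson II equation at zero spectral parameter, and $2c^\epsilon$ is its reflection coefficient. For radial $A$, the limit $\epsilon\downarrow 0$ of this coefficient was analyzed in \cite[Section 4]{AssainovaKMM17}, where it is shown to be twice the radius when $A$ is a positive multiple of the characteristic function of a disk. The device of integrating the square of a spinor to obtain a subharmonic function is familiar from Smirnov's work on the Ising model \cite{Smirnov10}.
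\end{myremark}

\section{The Mountain-Pass Convolution}
\label{sec:convolution}
Throughout this section $h_1$, $h_2$, $E_1$, and $E_2$ are as in Theorem~\ref{theorem:convolution}. For $P=(w_1,w_2)\in\C^2$ we put
\begin{equation}
\Phi(P):=h_1(w_1)+h_2(w_2),\qquad z:=w_1+w_2,\qquad\cE_1:=E_1\times\C,\qquad\cE_2:=\C\times E_2.
\end{equation}
Let $\ell_z$ be the complex line on which $w_1+w_2$ has the value $z$. Then $H(z)$ is the infimum of $\max_\Gamma\Phi$ over paths $\Gamma$ in $\ell_z$ from $\cE_1$ to $\cE_2$. The function $\Phi$ is pluriharmonic off $\cE_1\cup\cE_2$. It is uniformly continuous, because each $h_j$ is continuous and has a bounded gradient near infinity. By \eqref{eq:potential}, $\Phi\to+\infty$ at infinity on $\ell_z$, uniformly for bounded $z$.

\subsection{The two basins}
For $P\in\ell_z$, let $m_j(P)$ be the infimum of $\max_\Gamma\Phi$ over paths $\Gamma$ in $\ell_z$ from $P$ to $\cE_j$. A competing path for $m_1(P)$ yields one for $m_1(P+(a,b))$: translate it by $(0,a+b)$, which preserves $\cE_1$, and prefix the segment from $P+(a,b)$ to $P+(0,a+b)$. Hence $m_1$ is uniformly continuous, and by symmetry so is $m_2$. The function $H(z)=\inf_{w\in E_2}m_1(z-w,w)$ is therefore continuous as well. Joining two paths at $P$ shows that
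\begin{equation}
H(z)=\inf_{P\in\ell_z}\max\{m_1(P),m_2(P)\}.
\label{eq:H-m}
\end{equation}

Each component of $\ell_z\cap\{\Phi<t\}$ is bounded, and $\Phi=t$ on its boundary. So $\Phi$ cannot be harmonic on the component, which must therefore meet $\cE_1\cup\cE_2$. Letting $t\downarrow\Phi(P)$, we deduce that
\begin{equation}
\min\{m_1,m_2\}=\Phi.
\label{eq:min-m}
\end{equation}
We call the closed set $B_j:=\{m_j=\Phi\}$ the \emph{basin} of $\cE_j$. According to \eqref{eq:H-m} and \eqref{eq:min-m},
\begin{equation}
\cE_j\subset B_j,\qquad B_1\cup B_2=\C^2,\qquad\text{and}\qquad\Phi\ge H(z)\ \text{on $B_1\cap B_2$}.
\label{eq:basins}
\end{equation}
In particular, \emph{the two basins divide the open set $\{\Phi<H(z)\}\subset\C^2$ into two disjoint open parts.} The next lemma lists the ways in which they can come into contact at the level $H(z)$.

\begin{lemma}
Let $z\notin E_1+E_2$, and set $T_j:=\{P\in\ell_z\cap B_j:\Phi(P)<H(z)\}$. Then $\Phi$ is nowhere locally constant on $\ell_z\setminus(\cE_1\cup\cE_2)$, and at least one of the sets
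\[
\cE_1\cap\overline{T_2},\qquad\overline{T_1}\cap\cE_2,\qquad\overline{T_1}\cap\overline{T_2}
\]
is nonempty.
\label{lemma:pass}
\end{lemma}
\begin{proof}
The sets $\ell_z\cap\cE_1$ and $\ell_z\cap\cE_2$ are disjoint, compact, and full. By Janiszewski's theorem, the complement of their union in $\ell_z$ is connected. On this complement $\Phi$ is harmonic and unbounded, so it is nowhere locally constant and has no local minimum. The compact set $S:=\ell_z\cap\{\Phi\le H(z)\}$ is consequently the union of the two compact sets $S_j:=\overline{T_j}\cup(S\cap\cE_j)$.

Suppose that $S_1\cap S_2=\emptyset$. Then $S_1$ misses $\cE_2$ and $S_2$ misses $\cE_1$. So $S_1$ and $S_2$ have disjoint open neighborhoods $N_1$ and $N_2$ in $\ell_z$ with $N_1\cap\cE_2=N_2\cap\cE_1=\emptyset$. For small $\delta>0$ the set $\ell_z\cap\{\Phi<H(z)+\delta\}$ lies in $N_1\cup N_2$. It contains a path from $\cE_1$ to $\cE_2$, and this path would have to start in $N_1$ and end in $N_2$, which is impossible. Hence $S_1\cap S_2\neq\emptyset$, and the lemma follows.
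\end{proof}

\subsection{Superharmonicity}
We will often use $(z,w)$, with $w:=w_1$, as coordinates on $\C^2$. The following local lemma says that a contact of the third kind in Lemma~\ref{lemma:pass} persists when $z$ is varied, however degenerate the saddle point may be.
\begin{lemma}
Let $\varphi(z,w)$ be holomorphic near $P_0=(z_0,w_0)$, with $\varphi(P_0)=0$ and $\varphi(z_0,\cdot)\not\equiv 0$. Suppose that near $P_0$ the set $\{\re(\varphi)<0\}$ is the union of disjoint open sets $\cT_1$ and $\cT_2$, and that $P_0\in\overline{\cT_1}\cap\overline{\cT_2}$. Then for each small $\rho>0$ there is $r>0$ such that, whenever $|z-z_0|<r$, the set $\overline{\cT_1}\cap\overline{\cT_2}$ contains a point $(z,w)$ with $|w-w_0|<\rho$.
\label{lemma:roots}
\end{lemma}
\begin{proof}
Take $\rho$ so small that $w_0$ is the only zero of $\varphi(z_0,\cdot)$ in $D(w_0,\rho)$, and let $n$ be its multiplicity. By Rouch\'e's theorem there is $r>0$ such that, for $|z-z_0|<r$ and $|\eta|<r$, the equation $\varphi(z,w)=\eta$ has $n$ roots in the interior of $D(w_0,\rho)$ and none on its boundary. If $\re(\eta)<0$, each root gives a point of $\cT_1$ or of $\cT_2$. The number $n_j$ of roots belonging to $\cT_j$, counted with multiplicity, is locally constant in $(z,\eta)$ and hence constant. Also $n_j\ge 1$, since each point of $\cT_j$ close enough to $P_0$ is a root for some such $(z,\eta)$.

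For $\re(\eta)<0$, form the resultant
\[
R_\eta(z):=\prod(w'-w''),
\]
where $w'$ runs over the roots belonging to $\cT_1$ and $w''$ over those belonging to $\cT_2$. The power sums of each group of roots are locally given by contour integrals, so $R_\eta$ is holomorphic for $|z-z_0|<r$. It has no zeros, and it is bounded independently of $\eta$. As $\eta\to 0$, all roots over $z_0$ tend to $w_0$, so $R_\eta(z_0)\to 0$. By the theorems of Montel and Hurwitz, $R_\eta(z)\to 0$ for every $z$ with $|z-z_0|<r$. Along a suitable sequence $\eta\to 0$, a root from the first group and a root from the second therefore have a common limit $w$. This limit is a zero of $\varphi(z,\cdot)$, so $|w-w_0|<\rho$.
\end{proof}

\begin{lemma}
The function $H$ is superharmonic on $\C\setminus(E_1+E_2)$.
\label{lemma:superharmonic}
\end{lemma}
\begin{proof}
Suppose not. Then on some closed disk that misses $E_1+E_2$, the function $H$ lies somewhere below the harmonic function $k$ having the same boundary values. For small $\kappa>0$, the function $H-k-\kappa|z|^2$ attains its minimum over the disk at an interior point $z_0$. After adding a real affine function to $k$, we have $H\ge k+\kappa|z-z_0|^2$, with equality at $z_0$. Thus, on a smaller closed disk $D$ centered at $z_0$,
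\begin{equation}
H(z_0)=k(z_0)\qquad\text{and}\qquad H(z)>k(z)\quad\text{for $z\neq z_0$}.
\label{eq:touch}
\end{equation}
Put $\Psi(z,w):=h_1(w)+h_2(z-w)-k(z)$ for $z\in D$. By \eqref{eq:basins} and \eqref{eq:touch}, the basins divide $\{\Psi<0\}$ into two disjoint relatively open sets, and
\begin{equation}
\text{$\Psi>0$ at every point of $B_1\cap B_2$ with $z\in D\setminus\{z_0\}$.}
\label{eq:strict}
\end{equation}
We now apply Lemma~\ref{lemma:pass} at $z_0$ and exclude each alternative.

Suppose first that $(z_0,w_0)\in\cE_1\cap\overline{T_2}$, and take points $(z_0,\xi_n)\in T_2$ with $\xi_n\to w_0$. Since $D-w_0$ misses $E_2$, the function $\Psi(\cdot,\xi_n)$ is harmonic on $D$ for large $n$. It is negative at $z_0$. By the minimum principle, the component of $\{z\in D:\Psi(z,\xi_n)<0\}$ containing $z_0$ includes a point $z_n\in\del D$, and by connectedness $(z_n,\xi_n)\in B_2$. A limit point $(z_*,w_0)$ of this sequence lies in $B_2$ and in $\cE_1\subset B_1$. It has $z_*\in\del D$ and $\Psi(z_*,w_0)\le 0$, contrary to \eqref{eq:strict}. So $\cE_1\cap\overline{T_2}$ is empty. Exchanging the roles of $w_1$ and $w_2$ shows that $\overline{T_1}\cap\cE_2$ is empty too.

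There must therefore be a point $P_0\in\overline{T_1}\cap\overline{T_2}$, and it lies outside $\cE_1\cup\cE_2$. We have $\Psi(P_0)\le 0$ by continuity and $\Psi(P_0)\ge 0$ by \eqref{eq:basins}. Near $P_0$ the function $\Psi$ is pluriharmonic, so $\Psi=\re(\varphi)$ with $\varphi$ holomorphic and $\varphi(P_0)=0$. By Lemma~\ref{lemma:pass}, $\varphi(z_0,\cdot)\not\equiv 0$. Lemma~\ref{lemma:roots}, applied to $\cT_j:=B_j\cap\{\Psi<0\}$, now yields points of $B_1\cap B_2$ with $\Psi\le 0$ over every $z$ near $z_0$. This also contradicts \eqref{eq:strict}.
\end{proof}

\subsection{Connectedness of sublevel sets}
\begin{lemma}
If $h_1$ and $h_2$ are smooth and have no critical points, then $\{H<t\}$ is nonempty and connected for every $t\in\mathbb{R}$.
\label{lemma:connected}
\end{lemma}
\begin{proof}
Since $|\nabla h_j|\to 1$ at infinity, $|\nabla h_j|$ is bounded away from zero. The smooth vector field $\nabla h_j/|\nabla h_j|^2$ is then bounded, so its flow is complete. This flow identifies $\C$ with $\mathbb{R}\times\{h_j=0\}$ in such a way that $h_j$ becomes the first coordinate. Each set $\{h_j<t\}$ is therefore homeomorphic to $\C$. The same argument applies to $\Phi$, and shows that $\cO:=\{\Phi<t\}$ is homeomorphic to $\C^2$.

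By \eqref{eq:min-m}, $\cO$ is the union of the open sets $\cO_j:=\{m_j<t\}$. We claim that $\cO_1$ is nonempty and connected. Fix a closed disk $D\supset E_1$, and choose $s>0$ so large that
\[
h_1(a)+h_2(b-a-s)<t\quad\text{for all $a,b\in D$.}
\]
This is possible by \eqref{eq:potential}. In the coordinates $(w_1,w_2)$, for each $b\in D$ the disk $\{(a,b-a-s):a\in D\}$ lies in $\ell_{b-s}\cap\cO$, contains $(b,-s)$, and meets $\cE_1$. So the connected set $D\times\{-s\}$ is contained in $\cO_1$. Now let $P$ be any point of $\cO_1$. There is a path in the line $\ell_z$ through $P$, along which $\Phi<t$, from $P$ to a point $(a,b)$ with $a\in E_1$. The whole of this path lies in $\cO_1$. So does the connected set $\{a\}\times\{h_2<t-h_1(a)\}$, which contains both $(a,b)$ and $(a,-s)$. This proves the claim, and by symmetry $\cO_2$ is nonempty and connected as well.

As $\cO$ is connected, $\cO_1\cap\cO_2\neq\emptyset$. In the Mayer-Vietoris sequence
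\[
\mathrm{H}_1(\cO)\longrightarrow\widetilde{\mathrm{H}}_0(\cO_1\cap\cO_2)\longrightarrow\widetilde{\mathrm{H}}_0(\cO_1)\oplus\widetilde{\mathrm{H}}_0(\cO_2)
\]
the two outer terms vanish, so $\cO_1\cap\cO_2$ is connected. By \eqref{eq:H-m}, its image under the map $(w_1,w_2)\mapsto w_1+w_2$ is exactly $\{H<t\}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:convolution}]
We have shown that $H$ is continuous, and superharmonicity is Lemma~\ref{lemma:superharmonic}. For large $|z|$, each path from $E_1$ to $z-E_2$ contains a point $w$ with $|w|=|z-w|\ge\tfrac12|z|$. At this point \eqref{eq:potential} gives $h_1(w)+h_2(z-w)\ge\re(z)+2(c_1+c_2)\ln(|z|/4)$, which proves \eqref{eq:H-growth}.

Now let $h_1$ and $h_2$ be smooth and without critical points. Suppose that \eqref{eq:min-principle} fails for some $V$, and put $t:=\min_{\del V}H$. The connected set $\{H<t\}$ meets $V$ but not $\del V$, so it is contained in $V$. Then $H$ is bounded below on $\C$, whereas Lemma~\ref{lemma:connected} says that all of its sublevel sets are nonempty. Hence \eqref{eq:min-principle} holds.
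\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:BM}]
By \eqref{eq:hulls} we may assume that $E$ and $F$ are full. Take regular sets $E^{(n)}\downarrow E$ and $F^{(n)}\downarrow F$. Lemma~\ref{lemma:Dirac} provides smooth potentials $h_{1,n}$ on $E^{(n)}$ and $h_{2,n}$ on $F^{(n)}$, without critical points, whose weights are at least $\gamma(E)-1/n$ and $\gamma(F)-1/n$ respectively. By Theorem~\ref{theorem:convolution}, their convolution $H_n$ is a test function for $E^{(n)}+F^{(n)}$. Lemma~\ref{lemma:comparison} and \eqref{eq:H-growth} then give
\[
\gamma(E^{(n)}+F^{(n)})\ge\gamma(E)+\gamma(F)-2/n.
\]
The compact sets $E^{(n)}+F^{(n)}$ decrease to $E+F$, so the theorem follows from (F1).
\end{proof}

\section{The Cases of Equality}
\label{sec:equality}
Until the end of the proof of Lemma~\ref{lemma:affine}, we assume that $E$ and $F$ are full, have positive capacity, and give equality in \eqref{eq:BM}. We set
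\begin{equation}
K:=\widehat{E+F},\qquad\lambda:=\gamma(E)/\gamma(K)\in(0,1),
\label{eq:K-lambda}
\end{equation}
so that $\gamma(F)=(1-\lambda)\gamma(K)$.

\subsection{Passage to the limit}
Let $h_{1,n}$, $h_{2,n}$, and $H_n$ be as in the proof of Theorem~\ref{theorem:BM}. By Lemma~\ref{lemma:comparison} the weight of $h_{1,n}$ is at most $\gamma(E^{(n)})$, so it tends to $\gamma(E)$. Let $D$ be any large closed disk. On $\del D$ the functions $h_{1,n}$ and their gradients are uniformly bounded. Since these functions have no critical points, they obey both the maximum and the minimum principle, and so they are uniformly bounded on $D$. Their Laplacians are positive measures of bounded mass, and Green's identity therefore bounds $\iint_D|\nabla h_{1,n}|^2$ uniformly in $n$.

Suppose that $D(p,1)\subset D$ and $r<\rho<1$. The oscillation of $h_{1,n}$ on $D(p,r)$ is at most its oscillation on the circle $|z-p|=\rho$, and hence at most the integral of $|\nabla h_{1,n}|$ around that circle. Applying the Cauchy-Schwarz inequality and integrating with respect to $\dd\rho/\rho$ gives Lebesgue's classical estimate
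\[
\Big(\operatorname*{osc}_{D(p,r)}h_{1,n}\Big)^2\ln(1/r)\le 2\pi\iint_D|\nabla h_{1,n}|^2.
\]
Thus the $h_{1,n}$ are locally equicontinuous. Along a subsequence they converge locally uniformly, and their measures converge weakly. The limit $h_1$ is a potential of weight $\gamma(E)$ on $E$. In the same way we may assume that $h_{2,n}\to h_2$, a potential of weight $\gamma(F)$ on $F$.

We use the notation of Section~\ref{sec:convolution} for these limits, with $E_1=E$ and $E_2=F$. Then $H_n\to H$ locally uniformly. Indeed, for bounded $z$ the functions $h_{1,n}(w)+h_{2,n}(z-w)$ tend to $+\infty$ with $|w|$, uniformly in $n$, so only paths in a fixed bounded set matter in \eqref{eq:H}. On that set the functions converge uniformly. Moreover, every path from $E$ to $z-F$ competes for $H_n(z)$, and every path from $E^{(n)}$ to $z-F^{(n)}$ can be extended to one from $E$ to $z-F$ by two segments of length $o(1)$.

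Take $L_n\downarrow K$. After passing to a further subsequence of the potentials, we have $E^{(n)}+F^{(n)}\subset L_n$. Lemma~\ref{lemma:uniqueness} now applies to each of the sequences $h_{1,n}$, $h_{2,n}$, and $H_n$. For the last of these we use \eqref{eq:H-growth} and the assumption of equality. The conclusion is that, up to additive constants,
\begin{equation}
h_1=h_E\ \text{on $\Omega_E$},\qquad h_2=h_F\ \text{on $\Omega_F$},\qquad H=h_K\ \text{on $\Omega_K$}.
\label{eq:identify}
\end{equation}
In particular, \emph{$H$ is harmonic on $\Omega_K$.}

\subsection{Holomorphic dependence of the mountain pass}
\begin{lemma}
There is a holomorphic function $\omega$ on $\Omega_K$ such that $\omega(z)-\lambda z$ is bounded and, for all $z\in\Omega_K$,
\begin{equation}
\omega(z)\in\Omega_E,\qquad z-\omega(z)\in\Omega_F,\qquad G_E(\omega(z))=G_K(z).
\label{eq:subordination}
\end{equation}
\label{lemma:subordination}
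\end{lemma}
\begin{proof}
We work in $X:=\{(z,w):z\in\Omega_K,\ w\in\C\}$ and take all closures in $X$. Put
\[
\Psi(z,w):=h_1(w)+h_2(z-w)-H(z),\qquad\cT_j:=B_j\cap\{\Psi<0\},\qquad\Sigma:=\overline{\cT_1}\cap\overline{\cT_2}.
\]
By \eqref{eq:basins}, the sets $\cT_1$ and $\cT_2$ are open and disjoint, and $\Psi=0$ on $\Sigma$. Since $H$ is continuous on $\C$, it follows that $w$ is bounded on $\Sigma$ whenever $z$ is bounded. We will show that $\Sigma$ is the graph of the required function.

\emph{Step 1: $\overline{\cT_2}$ misses $\cE_1$, and $\overline{\cT_1}$ misses $\cE_2$.} Suppose that points $(z_n,\xi_n)\in\cT_2$ converge to $(z_0,w_0)\in X$ with $w_0\in E$. The function $k_0:=\Psi(\cdot,w_0)$ is harmonic on $\Omega_K$. It equals $-2\gamma(E)\ln|z|+O(1)$ near infinity, so it is not constant. Choose $r>0$ so that $D:=D(z_0,3r)\subset\Omega_K$ and $k_0$ has no critical point in $D\setminus\{z_0\}$. For large $n$ the functions $k_n:=\Psi(\cdot,\xi_n)$ are harmonic near $D$, and they converge there to $k_0$ together with their gradients. So there is $\delta>0$ with $|\nabla k_n|\ge\delta$ on the annulus $r\le|z-z_0|\le 3r$ for all large $n$.

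By the minimum principle, the component of $D\cap\{k_n<0\}$ containing $z_n$ meets the circle $|z-z_0|=2r$. Following the steepest descent of $k_n$ from there for arc length $r$, we reach a point $z_n'$ of the same component with $k_n(z_n')\le-\delta r$. Then $(z_n',\xi_n)\in\cT_2$. A limit point of this sequence lies in $B_2\cap\cE_1\subset B_2\cap B_1$ and has $\Psi<0$, contrary to \eqref{eq:basins}. The other assertion follows by symmetry.

\emph{Step 2: local structure of $\Sigma$.} By Step 1 and Lemma~\ref{lemma:pass}, the set $\Sigma$ misses $\cE_1\cup\cE_2$ and meets $\ell_z$ for every $z\in\Omega_K$. At each point of $\Sigma$ we have $\dd\Psi=0$, for otherwise $\{\Psi<0\}$ would be connected near that point. In view of \eqref{eq:identify}, this means that
\begin{equation}
G_E(w)=G_F(z-w)=G_K(z)\quad\text{on $\Sigma$}.
\label{eq:matching}
\end{equation}
Because $G_E$ is not constant, each compact set $\Sigma\cap\ell_z$ consists of a finite number $N(z)\ge 1$ of points. Also, $\Psi$ is pluriharmonic near $\Sigma$, so Lemma~\ref{lemma:roots} shows that the projection $\Sigma\to\Omega_K$ is an open map.

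Fix $z_0\in\Omega_K$. Over a small disk about $z_0$, the set $\Sigma$ lies in small disjoint neighborhoods of the points of $\Sigma\cap\ell_{z_0}$. Since $G_E$ and $G_K$ are not constant, the solutions of $G_E(w)=G_K(z)$ in these neighborhoods form a finite unbranched covering of the punctured disk, with holomorphic local sections. The part of $\Sigma$ in this covering is closed, and it is also open because the projection is an open map. So $N$ is constant on the punctured disk, and by openness again its value there is at least $N(z_0)$. As $\Omega_K$ is connected, $N$ equals a constant $N_0$ off a discrete subset of $\Omega_K$, and $N\le N_0$ everywhere.

\emph{Step 3: behavior at infinity.} Let $z\to\infty$ with $(z,w)\in\Sigma$. If $w$ stayed bounded along a sequence, then along it $\Psi=-2\gamma(E)\ln|z|+O(1)$, whereas $\Psi=0$ on $\Sigma$. Thus $w\to\infty$. By \eqref{eq:hK} the function $G_E$ is univalent near infinity, so \eqref{eq:matching} determines $w$ uniquely for large $z$ and gives $w=\lambda z+O(1)$. Hence $N\equiv 1$, and $\Sigma$ is the graph of a function $\omega$. This function is bounded on bounded sets and has a closed graph, so it is continuous. By Step 2 it is holomorphic off a discrete set, and therefore on all of $\Omega_K$. The relations \eqref{eq:subordination} follow from Step 1 and \eqref{eq:matching}.
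\end{proof}
\begin{myremark}
Near infinity, \eqref{eq:matching} says that $G_K^{-1}=G_E^{-1}+G_F^{-1}$. This resembles Voiculescu's rule for free convolution \cite{Voiculescu86}, with $\omega$ in the role of the subordination function \cite{Biane98}. No result from free probability is used here.
\end{myremark}

\subsection{Homothety and convexity}
\begin{lemma}
There is $b\in\C$ such that $E\subset\lambda K+b$ and $F\subset(1-\lambda)K-b$.
\label{lemma:affine}
\end{lemma}
\begin{proof}
The function $f_E\circ\omega$ is admissible for $K$, and its derivative at infinity is $\gamma(E)/\lambda=\gamma(K)$. By (F1), $f_E\circ\omega=f_K$. Then \eqref{eq:hK} and \eqref{eq:subordination} show that $(q_E\circ\omega)^2=q_K^2$. So the coefficient of $s$ in \eqref{eq:Smith} is the same for $E$ at $\omega(z)$ as it is for $K$ at $z$. This coefficient is positive for large $|z|$.

Fix $z$ with $|z|$ large. The function $\omega$ is univalent near infinity and bounded on bounded sets, so for small $s$ the full preimage of $D(\omega(z),s)$ lies in a disk $D(z,s')$ with $s'=s/|\omega'(z)|+o(s)$. Composition with $\omega$ therefore turns admissible functions for $E\cup D(\omega(z),s)$ into admissible functions for $K\cup D(z,s')$. Consequently
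\[
\gamma(E\cup D(\omega(z),s))\le\lambda\,\gamma(K\cup D(z,s')).
\]
Expand both sides by \eqref{eq:Smith}. The constant terms cancel, and the linear terms give $|\omega'(z)|\le\lambda$. But $\omega'$ is holomorphic at infinity, with value $\lambda$ there. By the maximum principle $\omega'\equiv\lambda$, and so $\omega(z)=\lambda z+b$. The lemma now follows by taking complements in the first two relations of \eqref{eq:subordination}.
\end{proof}

The last ingredient is a consequence of Fisher's theorem.
\begin{lemma}
If $J\subset K$ are full compact sets with $\gamma(J)=\gamma(K)>0$, then $J^*=K^*\neq\emptyset$.
\label{lemma:essential}
\end{lemma}
\begin{proof}
By (F1), $f_K$ is the restriction of $f_J$ to $\Omega_K$. Since $|f_J|<1$ on $\Omega_J$, (F4) shows that $K^*\cap\del K\subset J$. In particular the boundary of the interior of $K$ lies in $J$, and because $J$ is full, so does the interior itself. Hence $K^*\subset J$. The set $K\setminus K^*$ is covered by countably many compact sets of zero capacity. It follows from (F1) that $K^*\neq\emptyset$, and also that $\gamma(K\cap D)=0$ for every closed disk $D$ with $\gamma(J\cap D)=0$. This gives $K^*\subset J^*$, and the reverse inclusion is clear.
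\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:equality}]
By \eqref{eq:hulls} we may assume that $E$ and $F$ are full. If $E$ is convex and $F=aE+b$ with $a>0$, then $E+F=(1+a)E+b$, and equality holds by (F1).

Conversely, suppose that equality holds, and define $K$ and $\lambda$ by \eqref{eq:K-lambda}. Translating $E$ and $F$ in opposite directions, we may take $b=0$ in Lemma~\ref{lemma:affine}. The two inclusions in that lemma are between sets of equal capacity, so Lemma~\ref{lemma:essential} gives
\[
E^*=\lambda K^*\qquad\text{and}\qquad F^*=(1-\lambda)K^*.
\]
For each $p\in F$ the translate $E+p$ lies in $K$, and so $E^*+p\subset K^*$. Thus
\begin{equation}
\lambda K^*+(1-\lambda)K^*\subset\lambda K^*+F\subset K^*.
\label{eq:final}
\end{equation}
This forces the compact set $K^*$ to be convex. Otherwise some open segment with endpoints in $K^*$ would miss $K^*$, contrary to \eqref{eq:final}. Comparing support functions in the second inclusion of \eqref{eq:final}, we then find that $F\subset(1-\lambda)K^*=F^*\subset F$. Hence $F=(1-\lambda)K^*$, and by symmetry $E=\lambda K^*$.
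\end{proof}

Two comments on the hypothesis of positive capacity complete the picture.
\begin{itemize}
\item If $\gamma(F)=0<\gamma(E)$, then equality holds in \eqref{eq:BM} if and only if $F$ is a single point. Indeed, in the case of equality Lemma~\ref{lemma:essential} gives $(\widehat{E})^*+p=(\widehat{E+F})^*$ for every $p\in F$, and a nonempty compact set is not invariant under a nonzero translation.
\item If both capacities vanish, then equality just means that $E+F$ is removable. This can fail, since the sum of two copies of the middle-thirds Cantor set is an interval.
\end{itemize}

\end{document}
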